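\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}

\title{Fixed point free actions of $\SL_2$ on affine spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
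\maketitle

\begin{abstract}
We prove that $\SL_2$ acts algebraically and without fixed points on an affine space over any field of characteristic zero. This answers the fixed point problem for connected reductive groups in the negative.
\end{abstract}

\section{Introduction}

We work over a field $k$ of characteristic zero, with algebraic closure $\bar k$. For a commutative $k$-algebra $A$, we write $A^{[n]}$ for a \textit{polynomial ring} in $n$ variables over $A$. Two algebras $A$ and $B$ are \textit{stably isomorphic} if $A^{[m]}\cong B^{[n]}$ for some $m,n$, and $A$ is \textit{stably polynomial} if it is stably isomorphic to $k$. We abbreviate \textit{locally nilpotent derivation} to LND. A \textit{slice} of an LND $D$ is an element $s$ with $D(s)=1$. All group actions are algebraic, and an action is \textit{fixed point free} if it fixes no $\bar k$-point.

\medskip

The following question is known as the fixed point problem. It is one of the problems in Kraft's Bourbaki report \cite{Kraft}, and an affirmative answer is the first half of Kambayashi's linearization conjecture (\cite[Conjecture 3.1]{Kam}).

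\begin{prob}\label{Prob}
Does every action of a reductive group on $\A^n$ have a fixed point?
\end{prob}

Over $\mathbb{C}$ the answer is affirmative for tori (Bia{\l}ynicki-Birula, \cite{BB}), for finite cyclic groups (Petrie--Randall, \cite{PR}) and for finite $p$-groups (see \cite{Serre}). Our concern is with connected groups. Actions of connected semisimple groups on $\A^3$ and $\A^4$ are linearizable, by Kraft--Popov (\cite{KP}) and Panyushev (\cite{Pan}), and so they have fixed points. Fankhauser (\cite{Fan}) proved that a connected reductive group acting on a smooth acyclic affine variety has a fixed point when the quotient has dimension at most three. The second half of Kambayashi's conjecture was refuted by Schwarz (\cite{Sch}) and Knop (\cite{Knop}), but their examples are equivariant vector bundles over representations, and these have fixed points.

In topology, the compact group $\mathrm{SO}(3)$ acts without fixed points on a Euclidean space (Conner--Montgomery, \cite{CM}) and on a disk (Oliver, \cite{Oliver}). Those actions are not algebraic. To our knowledge, no connected reductive group was known to act algebraically on an affine space without fixed points. We show that the smallest semisimple group does so (see Theorem \ref{ThmA}).

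\smallskip
\noindent
\textbf{Theorem A:} For all sufficiently large $n$, the group $\PGL_2$, and hence also $\SL_2$, has a fixed point free action on $\A^n_k$.

\medskip

The same then holds for every reductive group over $\bar k$ with a simple factor of rank one (Corollary \ref{CorGroups}). We do not decide the case of simple groups of higher rank, and we do not estimate $n$.

Our starting point is the method by which Babu--Das (\cite{BD}) found slices for fixed point free LNDs of $\A^2$-fibrations. They extend the derivation trivially from $A$ to $A^{[m]}$. This keeps it fixed point free, while the stable structure theorem of Asanuma (\cite{As87}) turns the algebra into a symmetric algebra. For Problem \ref{Prob}, the same step shows that it is enough to find a fixed point free action on a \textit{stably} polynomial algebra. The stable isomorphism need not respect the action, and we build it from LNDs with slices. This leads to the following criterion (see Theorem \ref{ThmB}).

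\smallskip
\noindent
\textbf{Theorem B:} Let a non-trivial reductive group $G$ act linearly on $\A^n=\Spec k[x]$. Let $Z$ be a reduced $G$-stable closed cone, with ideal $(g_1,\dots,g_m)$, whose only fixed point is the origin. Let $\ell$ be an invariant linear form. Suppose that
\[
k[x,u_1,\dots,u_m,v_1,w_1,\dots,v_d,w_d]\Big/\Big(\ell-1-\sum u_ig_i-\sum v_jw_j\Big)
\]
is stably polynomial for all large $d$. Then $G$ has a fixed point free action on an affine space.

\medskip

For $\PGL_2$ we take a product of cones. One factor is a Veronese cone, and it behaves like a space having only $2$-torsion. A second factor behaves like a space having only $3$-torsion. It comes from the family of lines on the quintic del Pezzo threefold, described by Mukai--Umemura (\cite{MU}) and Furushima--Nakayama (\cite{FN}). The dihedral and octahedral orbits that occur in it were suggested by Oliver's topological example.

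Several other ideas are borrowed. Comparing two presentations of a ring after adjoining variables is due to Asanuma (\cite{As99}; see \cite{ADWW} for a recent account of stably polynomial algebras). Forcing algebras are due to Hochster (\cite{Hoc}). Our collapses imitate Whitehead's simple homotopy theory (\cite{Whi}), with the relation $[T\times\A^1,t]=0$ from the Grothendieck ring of varieties with exponentials (\cite{CL}) as the elementary move. Lemma \ref{LemModel} combines Jouanolou's device (\cite{Jou}) with Danielewski's fibre product argument (\cite{Dan}). We prove all that we use from these sources.

\medskip

Section \ref{SecPrelim} fixes terminology. Section \ref{SecNeg} develops a cut-and-paste calculus for varieties with a function. Section \ref{SecForce} converts that calculus into stable isomorphisms and proves Theorem B. Theorem A is proved in Section \ref{SecMain}, and Section \ref{SecEx} contains two examples.

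\section{Preliminaries}\label{SecPrelim}

\subsection*{Notation:}

$
\begin{array}{lll}
\OO(Z) &:& \text{Ring of regular functions on $Z$.}\\
V(g),\ D(g) &:& \text{Reduced zero locus of a function $g$, and its complement.}\\
Z\cup_{Z'}Y &:& \Spec\big(\OO(Z)\times_{\OO(Z')}\OO(Y)\big), \text{ for $Z'$ closed in affine varieties $Z$ and $Y$.}\\
V_n &:& \text{The $\SL_2$-module of binary forms of degree $n$.}
\end{array}
$

\subsection*{Definitions:}

An \textit{affine algebra} is a finitely generated $k$-algebra. A \textit{variety} is a reduced quasi-affine scheme of finite type over $k$; it may be reducible or empty. Locally closed subsets, including preimages, carry the reduced structure, and we describe them by their $\bar k$-points.

\medskip

A \textit{pair} $(U,h)$ is a variety $U$ with a function $h\in\OO(U)$, called its \textit{potential}. We often write just $U$. Morphisms of pairs respect potentials, subvarieties carry the restricted potential, and the potential of a product is the sum of the potentials. A factor $\A^m$ has potential $0$ unless another is indicated. Put
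\[
L=(\A^1,t),\qquad \Sigma=(\Gm,t).
\]
A \textit{cylinder} is a pair isomorphic to $T\times L$ for some pair $T$.

\medskip

Let $P$ be an affine algebra, $Q$ a finitely generated $P$-module and $f\in Q$. Choose a presentation $P^m\xrightarrow{\Phi}P^r\to Q\to 0$ and a lift $e\in P^r$ of $f$. The quotient of $P[u_1,\dots,u_m]$ by the entries of $\Phi u-e$ is a \textit{forcing algebra} of $f$ over $P$.

\subsection*{Preliminary results:}

We shall need the slice theorem (see \cite[Proposition 2.1]{Wri}).

\begin{thm}\label{Slice}
If an LND $\delta$ of a $k$-algebra $R$ has a slice $h$, then $R=\Ker(\delta)[h]=\Ker(\delta)^{[1]}$.
\end{thm}

Thus an affine pair is a cylinder exactly when its potential is a slice of some LND. The next lemma is the usual argument of Fitting.

\begin{lem}\label{Fitting}
Any two forcing algebras of $f\in Q$ over $P$ are stably isomorphic.
\end{lem}

\begin{proof}
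Changing the lift $e$ translates the variables $u$. Appending to $\Phi$ a column that lies in its image adjoins one free variable. So, for fixed generators of $Q$, two relation matrices $\Phi,\Phi'$ can be compared through $(\Phi\,|\,\Phi')$. Now append a generator, the image of some $v\in P^r$. We may then use the matrix $\left(\begin{smallmatrix}\Phi&-v\\0&1\end{smallmatrix}\right)$ and the lift $(e,0)$, and the algebra does not change. Two generating sets can be compared through their union.
\end{proof}

\section{Structure of negligible pairs}\label{SecNeg}

Let $Z$ be an affine pair and $g\in\OO(Z)$. If $D(g)$ is a cylinder, we call the passage from $Z$ to $V(g)$ an \textit{elementary collapse}. We write $Z\searrow Z'$ if finitely many elementary collapses lead from $Z$ to $Z'$. Let $\sim$ be the equivalence relation on isomorphism classes of affine pairs generated by $\searrow$ and by $Z\sim Z\times\A^1$. Both $\searrow$ and $\sim$ are preserved by taking the product with an affine pair.

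\begin{lem}\label{LemGlue}
\begin{enumerate}
\item[\rm(I)] If $Y\searrow Z'$ and $Z'$ is closed in an affine pair $Z$, then $Z\cup_{Z'}Y\searrow Z$.
\item[\rm(II)] If $Z\sim Z'$, then there is an affine pair $Y$ with $Y\searrow Z\times\A^a$ and $Y\searrow Z'\times\A^b$ for some $a,b$.
\end{enumerate}
\end{lem}

\begin{proof}
(I) The functions defining the collapses vanish on $Z'$. Extend them by zero on $Z$.

(II) The relation in the conclusion is reflexive and symmetric, and it holds for the generators of $\sim$. It remains to show that it is transitive. Let $Y_1$ relate $Z$ to $Z'$, and let $Y_2$ relate $Z'$ to $Z''$. After multiplying them by affine spaces, we may assume that both collapse to the same $Z'\times\A^b$. By (I), their union along $Z'\times\A^b$ collapses to $Y_1$ and to $Y_2$.
\end{proof}

Let $U$ be any pair. A \textit{model} of $U$ is a morphism of pairs $J\to U$, with $J$ affine, having the following property. For every morphism $T\to U$ from an affine variety, there is a $T$-isomorphism $(J\times_UT)\times\A^a\cong T\times\A^b$ for some $a,b$.

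An affine pair is a model of itself, and a product of models is a model of the product. A model of $U$ restricts to a model of each closed subvariety. If $U^\circ\subseteq U$ is open, then a model of $J\times_UU^\circ$ is a model of $U^\circ$, as one sees by applying the definition twice.

\begin{lem}\label{LemModel}
\begin{enumerate}
\item[\rm(I)] Every pair has a model, and any two models $J,J'$ satisfy $J\sim J'$.
\item[\rm(II)] Let $Z'$ be closed in an affine pair $(Z,h)$. Give
\[
Z^+=(Z\times\{0\})\cup(Z'\times\A^1)\subseteq Z\times\A^1
\]
the potential $h+u$, where $u$ is the coordinate of $\A^1$. Then $Z^+\sim J$ for every model $J$ of $Z\setminus Z'$.
\end{enumerate}
\end{lem}

\begin{proof}
(I) Every pair $U$ has the form $Z\setminus Z'$ as in (II): take for $Z$ the closure of the graph of the potential in $Z_0\times\A^1$, where $Z_0$ is affine and contains $U$ as an open subset. Let $g_1,\dots,g_r$ generate the ideal of $Z'$, and put
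\[
J=\Big\{\sum g_iv_i=1\Big\}\subseteq Z\times\A^r .
\]
This affine variety maps to $U$. Over an affine $T\to U$ the equation has a solution $v^0\in\OO(T)^r$. Then $(v,\tau)\mapsto v+\tau v^0$ is an isomorphism $(J\times_UT)\times\A^1\to T\times\A^r$. So $J$ is a model. For a second model $J'$, the definition gives $J\sim J\times_UJ'\sim J'$.

(II) Give $Z\times\A^r\times\A^1$ the potential $h+u\gamma$, where $\gamma=1-\sum g_iv_i$. On $D(\gamma)$ the potential is a slice of $\gamma^{-1}\partial_u$. Hence this pair collapses to $J\times\A^1$.

On the other hand, the sets $V(ug_1)\cap\dots\cap V(ug_{i-1})$ are stable under translations of $v$. On the open subset $D(ug_i)$ of such a set, the potential is a slice of $-(ug_i)^{-1}\partial_{v_i}$. After $r$ elementary collapses we reach $Z^+\times\A^r$.
\end{proof}

We call a pair \textit{negligible} if its models $J$ satisfy $J\times\Sigma^j\sim\emptyset$ for some $j\ge0$. The product of a negligible pair with any pair is negligible. Since $L\searrow\emptyset$, all cylinders are negligible. Multiplying a pair by $\A^1$ or by $\Sigma$ does not affect whether it is negligible.

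\begin{prop}\label{TwoThree}
Let $Z'$ be a closed subvariety of a pair $Z$. If two of $Z'$, $Z$ and $Z\setminus Z'$ are negligible, then so is the third.
\end{prop}

\begin{proof}
Replacing $Z$ by a model and $Z'$ by its preimage, we may assume that $Z$ is affine.

Suppose first that $Z'$ is negligible. Multiply everything by a suitable $\Sigma^j\times\A^a$. By Lemma \ref{LemGlue}(II), we may then assume that there is an affine pair $Y$ with $Y\searrow Z'$ and $Y\searrow\emptyset$. Put $X=Z\cup_{Z'}Y$, so that $X\searrow Z$ and $X\setminus Y=Z\setminus Z'$. Form $X^+=X\cup(Y\times\A^1)$ as in Lemma \ref{LemModel}. If functions $g_1,g_2,\dots$ collapse $Y$ to $\emptyset$, then $ug_1,ug_2,\dots$, extended by zero on $X$, collapse $X^+$ to $X$. Therefore $Z\sim X\sim X^+\sim J$ for a model $J$ of $Z\setminus Z'$. So $Z$ is negligible if and only if $Z\setminus Z'$ is.

Suppose next that $Z$ and $Z\setminus Z'$ are negligible. By Lemma \ref{LemModel}, $Z^+$ is negligible. It contains $Z$ as a closed subvariety, with complement $Z'\times\Sigma$. By the first case $Z'\times\Sigma$ is negligible, and hence so is $Z'$.
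\end{proof}

Write $U\simeq U'$ if, for every pair $T$, the product $U\times T$ is negligible exactly when $U'\times T$ is. This equivalence relation is compatible with products, and $U\simeq U\times\A^1\simeq U\times\Sigma$. Applying Proposition \ref{TwoThree} after multiplication by $T$ gives the rule that we shall use repeatedly.

\begin{cor}\label{Cut}
Let $Z'$ be closed in a pair $Z$. If one of $Z'$, $Z$ and $Z\setminus Z'$ is negligible, then the other two are related by $\simeq$.
\end{cor}

For a finite surjective morphism of affine pairs $\rho:Y\to(Z,h)$, define the affine pair
\[
C(\rho)=\big(\Spec(\OO(Z)+t\,\OO(Y)[t]),\ h+t\big).
\]

\begin{lem}\label{LemCone}
\begin{enumerate}
\item[\rm(I)] $C(\rho)$ contains $Z$ as a closed subvariety, with complement $Y\times\Sigma$.
\item[\rm(II)] Let $g\in\OO(Z)$ be such that $\rho^{-1}(V(g))\to V(g)$ is an isomorphism. Then $C(\rho)\simeq C(\rho^\circ)$, where $\rho^\circ$ is the restriction of $\rho$ over $D(g)$.
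\end{enumerate}
\end{lem}

\begin{proof}
(I) These are the subsets $V(t)$ and $D(t)$.

(II) The morphism $Y\times\A^1\to C(\rho)$ is finite and surjective. So the reduced zero locus of $g$ in $C(\rho)$ has as its ring the image of $\OO(C(\rho))$ in $\OO(\rho^{-1}(V(g)))[t]$. This locus is therefore the cylinder $V(g)\times L$. Its complement is $C(\rho^\circ)$.
\end{proof}

The pairs that will arise from $\PGL_2$ are
\[
M_n=\big(\{ab=c^n\}\subseteq\A^3,\ a\big),\qquad n=2,3 .
\]

\begin{lem}\label{LemCubic}
Let $\pi:\A^2\to\A^2$ be given by $\pi(p,e)=(p,\,e^3+pe)$. Then $C(\pi)\simeq M_3$.
\end{lem}

\begin{proof}
Let $Z=\Spec k[a,b_1,b_2]$ and $Y=\{e^3+ab_1e=ab_2\}\subseteq Z\times\A^1$, both with potential $a$. Let $\rho:Y\to Z$ be the projection. The equation of $Y$ reads $a(b_2-b_1e)=e^3$, so $Y\cong M_3\times\A^1$. As $Z$ is a cylinder, Lemma \ref{LemCone}(I) gives $C(\rho)\simeq M_3$.

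The reduced preimage of $V(a)$ maps isomorphically onto $V(a)$. Over $D(a)$, the coordinates $a,ab_1,ab_2$ identify $\rho$ with $\mathrm{id}_\Sigma\times\pi$. By Lemma \ref{LemCone}(II), $C(\rho)\simeq\Sigma\times C(\pi)$.
\end{proof}

The main result of this section expresses the fact that $2$ and $3$ are coprime.

\begin{prop}\label{Coprime}
The pair $M_2\times M_3$ is negligible.
\end{prop}

\begin{proof}
\underline{Step 1: reduction to a cusp.} The subvariety $V(b)$ of $M_n$ is $L$, so $M_n\simeq(\Gm\times\A^1,\,c^n/b)$. Hence
\[
M_2\times M_3\simeq\big(\Gm^2\times\A^2,\ c_1^2/b_1+c_2^3/b_2\big).
\]
Change coordinates by $1/b_1=\alpha\beta^2$, $1/b_2=\alpha\beta^3$, $x=\beta c_1$ and $y=\beta c_2$. The potential becomes $\alpha(x^2+y^3)$, which does not involve $\beta$. So it suffices to show that $(\Gm\times\A^2,\ \alpha(x^2+y^3))$ is negligible. This pair is the open subset $D(b)$ of
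\[
H=\big(\{ab=x^2+y^3\}\subseteq\A^4,\ a\big),
\]
and $V(b)\subseteq H$ is a cylinder. We are reduced to showing that $H$ is negligible.

\medskip
\underline{Step 2: moving the cusp to infinity.} Put
\[
q=\frac{(1+s\xi)^2+(s\eta-1)^3}{s}=2\xi+3\eta+s\xi^2-3s\eta^2+s^2\eta^3,
\]
and let $\Gamma=V(q)\subseteq\Spec k[s,\xi,\eta]$. The polynomial $q$ is irreducible, because it is so after inverting $s$ and is not divisible by $s$. Define $\nu:\Spec k[s,\omega]\to\Gamma$ by
\[
w=1+s\omega,\qquad \xi=(w^3-1)/s,\qquad \eta=(1-w^2)/s .
\]
With $g=1-s\eta$, we have
\[
w^2=g,\qquad \omega=\xi+w\eta,\qquad g\,\omega=\xi+\eta .
\]
The first two identities show that $\nu$ is finite, and hence surjective. They also show that $\omega=\xi$ on $\nu^{-1}(V(g))$, so this curve maps isomorphically onto $V(g)$. The third identity shows that $\nu$ is an isomorphism over $D(g)$.

Fix $i\in\{0,1\}$, and consider
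\[
\rho=\nu\times\mathrm{id}:\big(\A^2\times\Gm,\ u(s-i)\big)\longrightarrow\big(\Gamma\times\Gm,\ u(s-i)\big).
\]
Here $C(\rho^\circ)$ is a cylinder, so $C(\rho)$ is negligible by Lemma \ref{LemCone}(II). The source of $\rho$ is a cylinder, by means of $u^{-1}\partial_s$. By Lemma \ref{LemCone}(I), the target of $\rho$ is negligible.

\medskip
\underline{Step 3: comparison of two fibres.} Let $\mathcal H=(\{ab=q\}\subseteq\A^5,\ a)$, and let $\mathcal H_i$ be its fibre over $s=i$. Then $\mathcal H_1\cong H$, while $\mathcal H_0=\{ab=2\xi+3\eta\}$ is a cylinder. Consider
\[
E_i=\big(\mathcal H\times\A^1,\ a+u(s-i)\big).
\]
Its open subset $D(s-i)$ is a cylinder, so $E_i\simeq\mathcal H_i$.

We claim that $D(u)\subseteq E_i$ is negligible. Its part with $a\neq0$ has coordinates $a^{\pm1},u^{\pm1},s,\xi,\eta$, and is a cylinder by means of $u^{-1}\partial_s$. Its part with $a=0$ is the product of $\A^1$ with the target of $\rho$. Proposition \ref{TwoThree} proves the claim, and so $E_i\simeq V(u)=\mathcal H$. Thus $H\simeq\mathcal H\simeq\mathcal H_0$, and $H$ is negligible.
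\end{proof}

\section{Stably polynomial forcing algebras}\label{SecForce}

A \textit{triple} $(S,Q,f)$ consists of an affine algebra $S$, a finitely generated $S$-module $Q$ and an element $f\in Q$. Choose a surjection $\phi:k[x_1,\dots,x_n]\to S$. Let $F_d(\phi)$ be a forcing algebra of $f$ over $k[x_1,\dots,x_n,w_1,\dots,w_d]$, where the $w_j$ act on $Q$ as zero. We call the triple \textit{good} if $F_d(\phi)$ is stably polynomial for all large $d$. We write $\approx$ between two triples to say that both are good or neither is. We abbreviate $(R,R,h)$ to $[R,h]$.

\begin{lem}\label{Rules}
\begin{enumerate}
\item[\rm(I)] Goodness does not depend on $\phi$. Hence it is invariant under isomorphisms of triples, and under replacing $S$ by a quotient through which it acts on $Q$.
\item[\rm(II)] For $g_1,\dots,g_r\in Q$ and variables $t=(t_1,\dots,t_r)$,
\[
\Big(S[t],\ Q[t],\ f+\sum t_ig_i\Big)\approx\Big(S,\ Q\big/\textstyle\sum Sg_i,\ f\Big).
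\]
In particular, $(S[t],Q[t],f)\approx(S,Q,f)$ and $[R[t],h+tg]\approx[R/gR,h]$.
\end{enumerate}
\end{lem}

\begin{proof}
(I) Let $\phi':k[x'_1,\dots,x'_{n'}]\to S$ be another surjection, and let $\psi:k[x,x']\to S$ extend $\phi$ and $\phi'$. Choose $p_j\in k[x]$ with $\phi(p_j)=\phi'(x_j')$. In the coordinates $x_i,\ x_j'-p_j$, the map $\psi$ is $\phi$ extended by $n'$ variables that map to zero. By Lemma \ref{Fitting}, $F_d(\psi)$ is stably isomorphic to $F_{d+n'}(\phi)$. By symmetry, it is also stably isomorphic to $F_{d+n}(\phi')$.

(II) Let $\Phi$ present $Q$ over $k[x,w]$, and let $e,v_i$ lift $f,g_i$. Both triples have the forcing algebra defined by $\Phi u=e+\sum t_iv_i$.
\end{proof}

A \textit{ring triple} is a triple $(S,R,h)$ in which $R$ is an algebra, $S$ is a subalgebra, and there is $c\in R$ with
\[
cR\subseteq S,\qquad c\equiv1\pmod{hR}.
\]
For an ideal $I$ of $R$, the triple $(S,R/I,h)$ is again a ring triple once $S$ is replaced by its image. We make this replacement without comment. We say that $h$ is \textit{transversal} on $R/I$ if $R/I$ has a $k$-derivation $E$ with $E(h)\equiv1 \pmod h$.

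\begin{lem}\label{LemNil}
Let $(S,R,h)$ be a ring triple and $\mathfrak n$ the nilradical of $R$. If $h$ is transversal on $R/\mathfrak n$, then $(S,R,h)\approx(S,R/\mathfrak n,h)$.
\end{lem}

\begin{proof}
If $\mathfrak n\ne0$, choose $0\neq g\in\mathfrak n$ with $g\mathfrak n=0$. By Noetherian induction, it is enough to prove that $(S,R,h)\approx(S,R/gR,h)$.

Let $g_1,\dots,g_r$ generate $gR$ as an $S$-module, and put $\varepsilon=\sum t_ig_i\in R[t]$. Then $\varepsilon^2=0$ and $\varepsilon\mathfrak n=0$. With $c$ and $E$ as above, choose $b\in R$ such that $cE(h)+bh=1$ in $R/\mathfrak n$. The formula
\[
\alpha(z)=z+\varepsilon\,c\,E(z \bmod\mathfrak n),\qquad z\in R,
\]
defines a $k[t]$-automorphism of $R[t]$, whose inverse is obtained by changing the sign of $\varepsilon$. Both are congruent to the identity modulo $cR[t]\subseteq S[t]$, so $\alpha(S[t])=S[t]$. The $\alpha$-semilinear bijection $z\mapsto(1+\varepsilon b)\alpha(z)$ of $R[t]$ sends $h$ to $h+\varepsilon$. Thus $(S[t],R[t],h)\cong(S[t],R[t],h+\varepsilon)$. Now apply Lemma \ref{Rules}(II) to both sides.
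\end{proof}

\begin{lem}\label{LemRemove}
Let $(S,R,h)$ be a ring triple with $R$ reduced, and let $g\in R$ satisfy $gR\subseteq S$. Suppose that $h$ is a slice of an LND $\delta$ of $R[1/g]$, and that $h$ is transversal on $R/\sqrt{gR}$. Then
\[
(S,R,h)\approx(S,R/\sqrt{gR},h).
\]
\end{lem}

\begin{proof}
By Theorem \ref{Slice}, $R[1/g]$ is a polynomial ring over the reduced ring $\Ker(\delta)$. Its units therefore lie in $\Ker(\delta)$, and so $\delta(g)=0$. Since $R$ is reduced, $gR$ embeds in $R[1/g]$. For large $n$, the derivation $g^n\delta$ maps the generators of $R$, and hence all of $R$, into $gR$. It thus defines an LND $\delta'$ of $R$ with
\[
\delta'(R)\subseteq gR,\qquad \delta'(g)=0,\qquad \delta'(h)=g^n .
\]
The automorphism $\exp(t\delta')$ of $R[t]$ preserves $S[t]$ and $g^{n+1}R[t]$, and it sends $h$ to $h+tg^n$. Also $g^{n+1}R\subseteq Sg^n$. Applying Lemma \ref{Rules} to the modules $R$ and $R/g^{n+1}R$, we get
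\[
(S,R,h)\approx(S,R/Sg^n,h)\approx(S,R/g^{n+1}R,h).
\]
Lemma \ref{LemNil} completes the proof.
\end{proof}

Let $N$ be the cone of singular $2\times2$ matrices, with the trace as potential. It will serve as an equivariant substitute for $\Sigma$.

\begin{prop}\label{NegGood}
Let $Z$ be a negligible affine pair. Then, for some $j$, the triple $[\OO(Z\times N^j),\ell-1]$ is good, where $\ell$ is the potential of $Z\times N^j$.
\end{prop}

\begin{proof}
To an affine pair $(Y,h)$ attach the triple $[\OO(Y)[t^{\pm1}],\,h+t-1]$. Its goodness is unchanged when $Y$ is multiplied by $\A^1$. By Lemma \ref{LemRemove}, it is also unchanged by an elementary collapse, since $\partial_t$ provides transversality. The triple attached to $\emptyset$ is good, because its module is zero. As $Z\times\Sigma^{j-1}\sim\emptyset$ for some $j\ge1$, the assertion holds with $\Sigma^j$ in place of $N^j$.

We now exchange the factors one at a time. For any affine algebra $B$ and $h\in B$, three applications of Lemma \ref{Rules}(II), with the variables $u$, $d$ and $c$ in turn, give
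\begin{align*}
\big[B[a,b,c,d]/(ad-bc),\ h+a+d\big]
&\approx\big[B[a,b,c,d,u],\ h+a-ubc+d(1+ua)\big]\\
&\approx\big[B[a^{\pm1},b,c],\ h+a+a^{-1}bc\big]\\
&\approx\big[B[a^{\pm1}],\ h+a\big]. \qedhere
\end{align*}
\end{proof}

The next result lets us shrink the ring of scalars at the vertex of a cone. This is the step that will remove the fixed points.

\begin{prop}\label{Pinch}
Let $R=k\oplus R_1\oplus R_2\oplus\cdots$ be a reduced graded affine algebra, and let $\m$ be its irrelevant ideal. Let $\cc$ be a homogeneous ideal with radical $\m$. Put $S=k+\cc$ and $h=\ell-1$, where $\ell\in R_1$. Then $(S,R,h)\approx[R,h]$.
\end{prop}

\begin{proof}
The subalgebra $S$ has finite codimension in $R$. So $R$ is finite over $S$, and $S$ is affine by the Artin--Tate lemma. Put $R'=R[s,u]$ and $T=S+sR[s]$, and consider
\[
(S_0,R',h_0)=\big(T[u],\ R',\ h+us\big),\qquad
(S_1,R',h_1)=\big(T+uR',\ R',\ h+u(s-1)\big).
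\]
Both subalgebras contain $S[s,u]$. Further, $S_0$ contains the ideal $(\cc,s)R'$, and $S_1$ contains $(\cc,s,u)R'$. Modulo these ideals, $h_0$ and $h_1$ respectively are units, since $\ell$ becomes nilpotent. So both are ring triples.

By ``removing $D(g)$'' we mean applying Lemma \ref{LemRemove}. Grade $R'$ by $\deg s=0$ and $\deg u=1$. Every $g$ below is homogeneous, and $h_i+1$ is homogeneous of degree one. Hence the Euler derivation gives transversality at each step. The LND is $u^{-1}\partial_s$ when $g$ has the factor $u$, and $(s-i)^{-1}\partial_u$ when $g$ has the factor $s-i$. Let $c_1,\dots,c_m$ be homogeneous generators of $\cc$.

\smallskip
\underline{The first triple.} Removing $D(s)$ gives $(S[u],R[u],h)\approx(S,R,h)$. Alternatively, remove $D(c_1u),\dots,D(c_mu)$ in succession. We reach the ring $R'/u\m R'$. In this ring the ideal generated by $u$ is $u\,k[s,u]$, which lies in the image of $S_0$. So we may remove $D(u)$, and we get $(T,R[s],h)$.

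\smallskip
\underline{The second triple.} Removing $D(u)$ gives $(T,R[s],h)$. Alternatively, remove $D(c_1(s-1)),\dots,D(c_m(s-1))$. We reach $R'/(s-1)\m R'$. There the ideal generated by $s-1$ is $(s-1)k[s,u]$, so we may remove $D(s-1)$. Since $sR'\subseteq S_1$, the ring $S_1$ maps onto $R'/(s-1)=R[u]$. We get $[R[u],h]\approx[R,h]$.

\smallskip
Thus $(S,R,h)\approx(T,R[s],h)\approx[R,h]$.
\end{proof}

We can now prove Theorem B. Its hypothesis says precisely that $[\OO(Z),\ell-1]$ is good.

\begin{thm}\label{ThmB}
Let $G$ be a non-trivial reductive group, and let $Z$ be a $G$-stable closed cone in a $G$-module, whose only fixed point is the origin. Let $\ell$ be an invariant linear form such that $[\OO(Z),\ell-1]$ is good. Then $G$ has a fixed point free action on $\A^n_k$ for all large $n$.
\end{thm}

\begin{proof}
Put $R=\OO(Z)$ and $h=\ell-1$, and let $\m$ be the ideal of the origin. Write $R=R^G\oplus R_G$, where $R_G$ is the sum of the non-trivial irreducible submodules. The homogeneous ideal $\cc=R\cdot R_G$ defines the fixed locus, so its radical is $\m$. Put $S=k+\cc$. By Proposition \ref{Pinch}, $(S,R,h)$ is good.

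Since $R^G\cdot R_G\subseteq R_G$, we have $\cc=R_G+R_G\cdot R_G$. So the affine algebra $S$ is generated by a finite-dimensional submodule $W\subseteq R_G$. Let $W'$ be a $G$-module with no non-zero invariants, and put $P=\Sym(W\oplus W')$. Map $P$ onto $S$ by sending $W'$ to zero. As $G$ is non-trivial, we can take $\dim W'$ so large that the forcing algebras of $h\in R$ over $P$ are stably polynomial. The origin is the only fixed point of $\Spec P$.

Choose a finite-dimensional $G$-submodule $E_0\subseteq R$ that contains $h$ and generates $R$ over $P$. Choose a finite-dimensional $G$-submodule $E_1$ that generates the kernel of $P\otimes_kE_0\to R$. Regard the elements of $E_1$ as morphisms $\Spec P\to E_0$, and define the closed subscheme
\[
X=\{(w,u)\in\Spec P\times E_1\ :\ u(w)=h\}.
\]
It is $G$-stable, since $h$ is invariant. Its ring is a forcing algebra of $h$ over $P$, and so it is stably polynomial.

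A fixed point of $X$ would have $w=0$. Extend scalars to $\bar k$, and let $\m_P$ be the ideal of the origin in $P$. The equation $u(0)=h$ says that $1\otimes h-u\in\m_P\otimes E_0$. Mapping to $R$, we get $h\in\m_PR\subseteq\m$, which is false. So $X$ has no fixed point.

For all large $n$ there is $m$ with $X\times\A^m\cong\A^n$. Let $G$ act trivially on $\A^m$. The resulting action on $\A^n$ is fixed point free.
\end{proof}

\section{Fixed point free actions of $\PGL_2$}\label{SecMain}

Let $G=\PGL_2$. We construct cones $Z_2\simeq M_2$ and $Z_3\simeq M_3$. Each has an invariant linear potential and no fixed point except its vertex.

Let $Z_2=\{v^2:v\in\mathfrak{sl}_2\}\subseteq\Sym^2\mathfrak{sl}_2$, so that $Z_2=\mathfrak{sl}_2/\{\pm1\}$. Its potential is $-\det v$, which is an invariant linear form on $\Sym^2\mathfrak{sl}_2$. The vertex is the only fixed point, because $G$ stabilizes no line in $\mathfrak{sl}_2$.

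\begin{lem}\label{LemZ2}
$Z_2\simeq M_2$.
\end{lem}

\begin{proof}
The ring $\OO(Z_2)$ is the even part of $k[x,y,z]$, and the potential is $xy+z^2$. The open set $D(x^2)$ has coordinates $x^{\pm2}$, $z/x$ and $xy$. The potential there is $xy+x^2(z/x)^2$, so $D(x^2)$ is a cylinder. Its complement is $(\Spec k[z^2,y^2,yz],\ z^2)=M_2$.
\end{proof}

For a non-zero quadratic form $f(x,y)$, let $\partial_f=f(-\partial_y,\partial_x):V_4\to V_2$. The formation of $\partial_f$ is $\SL_2$-equivariant. Its kernel has dimension two, as one checks for $f=xy$ and $f=y^2$. Hence
\[
F=\big\{([f],[g])\in\PP(V_2)\times\PP(V_6)\ :\ g\in f\cdot\Ker(\partial_f)\big\}
\]
is a closed $G$-stable subset, and a $\PP^1$-bundle over $\PP(V_2)$. This is the family of lines mentioned in the introduction. We need only its explicit description. From now on we set $y=1$, and the words \textit{degree} and \textit{monic} refer to polynomials in $x$.

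\begin{lem}\label{LemTable}
The points of $F$, written with $f$ and $g$ monic, are the following. Here $\xi=x-m$, and $m,c,d,e$ are arbitrary.
\[
\begin{array}{c|l|l}
(\deg f,\deg g)& f & g\\ \hline
(0,0)&1&1\\
(0,1)&1&\xi\\
(1,1)&\xi&\xi\\
(1,5)&\xi&\xi^5+c\xi\\
(2,5)&\xi^2-d&\xi^5-d^2\xi\\
(2,6)&\xi^2-d&\xi^6+5d\xi^4-5d^2\xi^2-d^3+6e(\xi^5-d^2\xi)
\end{array}
\]
In the last row put $n=m-e$, $p=d-3e^2$, $r=e^3+pe$ and $\eta=x-n$. Then
\begin{align}
f&=\eta^2-2e\eta-2e^2-p,\label{eqf}\\
g&=\eta^6+5p\eta^4-20r\eta^3-5p^2\eta^2+4pr\eta-p^3-8r^2.\label{eqg}
\end{align}
\end{lem}

\begin{proof}
By equivariance under translations of $x$, we may compute the kernels with $m=0$. For $f=1$, $\xi$ and $\xi^2-d$, the kernel of $\partial_f$ has the basis
\[
\{1,\ x\},\qquad\{1,\ \xi^4\},\qquad\{\xi^3+d\xi,\ \ \xi^4+6d\xi^2+d^2\},
\]
respectively. Multiplying by $f$ gives the table.

Now substitute $\xi=\eta-e$ in the last row. This gives \eqref{eqf}. The coefficients of $\eta^5,\eta^4,\dots,\eta^0$ in $g$ are
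\begin{gather*}
0,\qquad 5(d-3e^2),\qquad -20e(d-2e^2),\qquad -5(d-3e^2)^2,\\
4e(d-2e^2)(d-3e^2),\qquad -(d-3e^2)^3-8e^2(d-2e^2)^2 .
\end{gather*}
Since $r=e(d-2e^2)$, this is \eqref{eqg}.
\end{proof}

Define
\[
Z_3=\big\{(A,B)\in\End V_2\times\End V_6\ :\ \im A\subseteq\langle f\rangle,\ \im B\subseteq\langle g\rangle\text{ for some }([f],[g])\in F\big\},
\]
with potential $\tr A+\tr B$. This cone is closed, because $F$ is projective. The group $G$ acts on it by conjugation and preserves the potential. By Schur's lemma, a fixed point consists of scalar matrices. These have rank at most one, so they are zero.

\begin{prop}\label{PropZ3}
$Z_3\simeq M_3$.
\end{prop}

\begin{proof}
For $A\neq0$, write $A=f\otimes\lambda$ with $f$ monic and $0\ne\lambda\in V_2^*$, and put $\deg A=\deg f$. Then $\tr A=\lambda(f)$. On the locus where $\deg A$ has a given value, $f$ and $\lambda$ are regular functions of $A$. Put $\deg0=-\infty$. We use the same conventions for $B=g\otimes\mu$.

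\medskip
\underline{Step 1: the locus $\deg B\le5$ is negligible.} Let $Z(i,j)$ be the closed subset of $Z_3$ on which $\deg A\le i$ and $\deg B\le j$. Consider the chain
\[
Z(-\infty,0)\subset Z(0,0)\subset Z(0,1)\subset Z(1,1)\subset Z(1,5)\subset Z(2,5).
\]
The first term is $(V_6^*,\mu(1))$, a cylinder. We claim that each successive difference is a cylinder.

In the steps to $Z(0,0)$, $Z(1,1)$ and $Z(2,5)$, the matrix $A$ is an arbitrary rank one matrix of the new degree. By Lemma \ref{LemTable}, there is exactly one monic $g$ within the degree bound such that $([f],[g])\in F$. This $g$ has constant degree and depends regularly on $f$. The matrix $B$ is $g\otimes\mu$, where $\mu\in V_6^*$ is arbitrary and may be zero. As $g$ is monic, we can take $\mu(g)=\tr B$ as one of the coordinates on $V_6^*$. So the difference is a cylinder.

In the steps to $Z(0,1)$ and $Z(1,5)$, the roles are reversed. Every $g$ of degree $1$ occurs in the second row of the table. Every $g$ of degree $5$ that occurs in the table occurs in the fourth row. In either case there is exactly one monic $f$ within the degree bound, and it depends regularly on $g$. Then $A=f\otimes\lambda$ with $\lambda$ arbitrary, and we take $\lambda(f)$ as a coordinate.

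By Proposition \ref{TwoThree}, $Z(2,5)$ is negligible. Hence $Z_3\simeq U$, where $U$ is the open subset on which $\deg B=6$.

\medskip
\underline{Step 2: removal of $\mu$.} Let $Y$ be the affine variety of all $(A,g)$ such that $g$ is monic of degree $6$ and $\im A\subseteq\langle f\rangle$ for some $([f],[g])\in F$. Give it the potential $\tr A$. The coordinates $\mu(g),\mu(1),\mu(x),\dots,\mu(x^5)$ identify $U$ with $Y\times(\A^7\setminus0)$, where the second factor has the first coordinate as its potential. In that factor the punctured first axis is a closed copy of $\Sigma$, and its complement is a cylinder. So $U\simeq Y$.

\medskip
\underline{Step 3: removal of $\lambda$.} Let $Y'\subseteq Y$ be defined by $A(1)=A(x)=0$. On $Y\setminus Y'$ we have $A=f\otimes\lambda$, with $(f,g)$ given by \eqref{eqf} and \eqref{eqg}. The parameters $n,p,e$ are regular functions of $(f,g)$. Together with $\lambda(1),\lambda(x),\lambda(f)$, they identify $Y\setminus Y'$ with the cylinder $\A^3\times(\A^2\setminus0)\times L$. Thus $Y\simeq Y'$.

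A point of $Y'$ is determined by $g$ and $A(x^2)=tf$, where $t=\tr A$. Hence $\OO(Y')$ is the subalgebra of $k[n,p,e,t]$ generated by the coefficients of $g$ and $tf$. By \eqref{eqg}, the coefficients of $g$ generate $k[n,p,r]$. The elements $1,e,e^2$ form a basis of $k[n,p,e]$ over $k[n,p,r]$. So \eqref{eqf} gives
\[
\OO(Y')=k[n,p,r][t,te,te^2]=k[n,p,r]+t\,k[n,p,e,t].
\]
That is, $Y'=\A^1\times C(\pi)$ with $\pi$ as in Lemma \ref{LemCubic}. Therefore $Y'\simeq M_3$.
\end{proof}

Theorem A now follows.

\begin{thm}\label{ThmA}
For all sufficiently large $n$, the group $\PGL_2$ has a fixed point free action on $\A^n_k$.
\end{thm}

\begin{proof}
By Lemma \ref{LemZ2} and Proposition \ref{PropZ3}, $Z_2\times Z_3\simeq M_2\times M_3$. So $Z_2\times Z_3$ is negligible, by Proposition \ref{Coprime}. By Proposition \ref{NegGood}, there is $j$ such that $[\OO(Z),\ell-1]$ is good, where $(Z,\ell)=Z_2\times Z_3\times N^j$.

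Let $\PGL_2$ act on $N$ by conjugation. The trace is invariant, and the only singular scalar matrix is $0$. So $Z$ is a $\PGL_2$-stable cone whose only fixed point is the origin, and $\ell$ is an invariant linear form. Theorem \ref{ThmB} applies.
\end{proof}

\begin{cor}\label{CorGroups}
Let $k=\bar k$, and let $H$ be a linear algebraic group whose identity component $H^\circ$ maps onto $\PGL_2$. Then $H$ has a fixed point free action on an affine space. In particular, this holds for every reductive group with a simple factor of rank one.
\end{cor}

\begin{proof}
Let $H^\circ$ act on $\A^n$ through Theorem \ref{ThmA}. The $H^\circ$-equivariant morphisms $H\to\A^n$ form an affine space of dimension $n\,[H:H^\circ]$, on which $H$ acts by right translation. A fixed point would be a constant morphism whose value is fixed by $H^\circ$.
\end{proof}

\section{Examples}\label{SecEx}

The first example returns to the subject of \cite{BD}. It gives a fixed point free LND of a polynomial ring that belongs to an action of $\SL_2$.

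\begin{ex}
Let $\SL_2$ act on $B=k^{[n]}$ as in Theorem A. Let $D$ be the LND defined by the upper triangular unipotent subgroup. We claim that $D(B)B=B$. Otherwise that subgroup fixes a $\bar k$-point $z$. Embed $\A^n$ equivariantly as a closed subset of an $\SL_2$-module. Then $z$ is a sum of highest weight vectors, all of non-negative weight. Its component of weight zero is fixed by $\SL_2$. This component is a limit of torus translates of $z$, so it lies in $\A^n$, a contradiction.

However, $D$ has no slice. Indeed, $D(B)$ lies in the sum of the non-trivial irreducible submodules of $B$, and that sum does not contain $1$.
\end{ex}

The second example shows that the factor $Z_3$ cannot be omitted.

\begin{ex}
Let $k=\mathbb{C}$, and let $A_4\subset\PGL_2$ be the tetrahedral group. It acts irreducibly on $\mathfrak{sl}_2$, so it fixes only the vertices of $Z_2$ and $N$. If $Z_2$ were negligible, Proposition \ref{NegGood} and Theorem \ref{ThmB} would give a fixed point free action of $A_4$ on some $\A^n$.

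No such action exists. By Smith theory, the fixed locus of the normal subgroup of order $4$ is $\mathbb{F}_2$-acyclic, so it has Euler characteristic $1$. The quotient group of order $3$ therefore has a fixed point on it (see \cite[\S7.2 and \S7.4]{Serre}). Hence neither $Z_2$ nor $M_2$ is negligible, although $M_2\times M_3$ is.
\end{ex}

\end{document}
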